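\documentclass[12pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm,enumitem}
\usepackage[margin=2cm]{geometry}
\setlist{topsep=3pt,partopsep=0pt,itemsep=1pt,parsep=0pt}
\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}{Lemma}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\Pk}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Sz}{\mathrm{Sz}}
\newcommand{\Fix}{\mathrm{Fix}}
\def\leq{\leqslant}
\def\geq{\geqslant}

\begin{document}

\title{The existence of $(v,k,1)$-designs with a prescribed transitive group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Cyclic designs are the simplest designs with a point-transitive group. This paper treats transitive groups whose point stabilizers may be large. For fixed $k$, we show that a transitive group of degree $v$, with order at most $\eps v^2$ and with at most $\eps v^2$ singular pairs of points, acts on a $(v,k,1)$-design if and only if its singular pairs can be covered by an invariant packing that satisfies one congruence. It follows that for every $k=2^j\geq4$, infinitely many Suzuki groups act primitively on $(v,k,1)$-designs, and that for $k=4$ all large Suzuki groups do. These designs are neither affine nor projective spaces. The criterion also applies to Frobenius groups of odd order and to cyclic groups, for every $k$.
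\end{abstract}

\noindent{\bf Keywords}: Steiner $2$-design; difference family; primitive group; Suzuki group; absorption

\section{Introduction}

A {\em packing} on a set $X$ of $v$ {\em points} is a family of $k$-subsets, called {\em blocks}, that covers each pair of points at most once. It is a {\em $(v,k,1)$-design} if it covers every pair. A permutation group $G$ on $X$ {\em acts on} the design if it preserves the family of blocks. The design is {\em cyclic} if $\Z_v$ acts on it, regularly on $X$. Throughout, $k\geq3$ is fixed and $m=\binom k2$.

Which transitive groups act on a $(v,k,1)$-design? For cyclic groups, Peltesohn \cite{Pel} answered this when $k=3$, and Zhang, Feng and Wang answered it when $k=4$.

\begin{Theorem}{\rm\cite{ZFW}}
The orders of cyclic $(v,4,1)$-designs are the integers $v\equiv1,4\pmod{12}$ other than $16$, $25$ and $28$.
\end{Theorem}

They posed the case $k\geq5$ as an open problem. At the opposite extreme from regular groups, the cyclotomic constructions of Bose \cite{Bose} and Wilson \cite{Wil} use groups of affine maps of a finite field, of order proportional to $v^2$. Individual groups can be treated by the computational method of Kramer and Mesner \cite{KM}. Kantor \cite{Kan} showed that any group of odd order acts on some design of each sufficiently large admissible order, but those actions are far from transitive.

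Simple groups are harder to prescribe. The flag-transitive examples \cite{BDD} are projective spaces, Witt--Bose--Shrikhande spaces and unitals, and in the last two classes $k$ grows with $v$. Work on Suzuki groups has concentrated on block-transitive actions (see \cite{Liu}). We know of no earlier infinite family with fixed $k$ and a point-primitive simple group, apart from projective spaces.

To state our criterion, let $G$ be transitive on $X$. An orbit of pairs or of blocks is {\em full} if its length is $|G|$, and {\em short} otherwise. For distinct points $x,x'$ put
$$c(x,x')=\tfrac1v\,\bigl|\{y:\ \{x,y\}\text{ and }\{x',y\}\text{ lie in the same full orbit}\}\bigr|.$$
The pair $\{x,x'\}$ is {\em singular} if its orbit is short or $c(x,x')>1/2$. The second alternative adds at most one orbit (Lemma \ref{lem:c}). A {\em core} for $G$ is a $G$-invariant packing such that
\begin{itemize}
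\item every singular pair is covered;
\item fewer than $m$ orbits of blocks contain no singular pair;
\item the number of orbits of uncovered pairs is divisible by $m$.
\end{itemize}

\begin{Theorem}\label{thm:main}
For every $k\geq3$ there is $\eps>0$ with the following property. Let $G$ be a transitive group of degree $v$ with $|G|\leq\eps v^2$ and with at most $\eps v^2$ singular pairs. Then $G$ acts on a $(v,k,1)$-design if and only if it has a core. Moreover, every core can be completed to such a design by adding full orbits of blocks.
\end{Theorem}

Nothing is assumed about the structure of $G$. Our main application is to simple groups.

\begin{Theorem}\label{thm:Sz}
Let $k\geq4$ be a power of $2$. Let $\sigma=\pm2^a$ satisfy $\sigma\equiv1\pmod{k-1}$, with $a$ sufficiently large. Then the Suzuki group $\Sz(2^{2a+1})$ acts primitively on the points of a $(v,k,1)$-design with
$$v=\sigma^4(2\sigma^2-1)(2\sigma^2-2\sigma+1).$$
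\end{Theorem}

For $k=2^j$ one can take $\sigma=2^a$ with $j\mid a$. For $k=4$ one can take $\sigma=(-2)^a$, so every sufficiently large Suzuki group acts primitively on a $(v,4,1)$-design.

The next theorem covers the whole range from regular groups to the groups of Bose and Wilson. Part (1) includes cyclic designs with a prescribed fixed-point-free multiplier group of odd order.

\begin{Theorem}\label{thm:Frob}
Let $v$ be sufficiently large in terms of $k$.
\begin{itemize}
\item[$(1)$] Let $G$ be a regular or Frobenius group of odd order and degree $v$, with point stabilizers of order $d$. Then $G$ acts on a $(v,k,1)$-design with all block orbits full if and only if $dk(k-1)$ divides $v-1$.
\item[$(2)$] A cyclic $(v,k,1)$-design exists if and only if $v\equiv1,k\pmod{k(k-1)}$.
\end{itemize}
\end{Theorem}

The proof uses the absorbing method of R\"odl, Ruci\'nski and Szemer\'edi \cite{RRS}, in the distributive form due to Montgomery \cite{Mon}. M\"uyesser and Pokrovskiy \cite{MP} developed that method for partition problems in groups, and Lemma \ref{lem:gadget} is a variant of the absorbers of Barber, K\"uhn, Lo and Osthus \cite{BKLO}. The step that works for every transitive group is the switch in Lemma \ref{lem:abs}.

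\section{Preliminaries}

Let $G$ be transitive on $X$. A full orbit of pairs is called a {\em colour}. Each colour is a regular graph on $X$ of degree $D=2|G|/v=2|G_x|$. A $k$-set is {\em rainbow} if its $m$ pairs have $m$ distinct colours. A set of colours is {\em tileable} if it can be partitioned into the colour sets of rainbow $k$-sets. For $G=\Z_v$, such a partition is a difference packing.

The orbit of a rainbow $k$-set $B$ is full, and it covers each pair whose colour occurs in $B$ exactly once. Indeed, exactly one element of $G$ maps the pair of that colour in $B$ onto the given pair. So the pairs whose colours lie in a tileable set can be covered exactly once by full block orbits.

The function $c$ is constant on orbits, and we write $c(u)$ for its value on a colour $u$.

\begin{Lemma}\label{lem:c}
\begin{itemize}
\item[$(1)$] The sum of $c(u)$ over all colours is less than $1$.
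\item[$(2)$] Suppose that each nonidentity element of $G$ has at most $\varphi$ fixed points and at most $\psi$ square roots. If $x\neq x'$, then $\{x,y\}$ and $\{x',y\}$ lie in the same orbit for at most $|G_x|(\varphi+\psi)$ points $y$.
\end{itemize}
\end{Lemma}

\begin{proof}
(1) Fix $x$. Each $y$ is counted in $c(x,x')$ for at most $D-1$ points $x'$, so $\sum_{x'}c(x,x')<D$. A colour $u$ contributes $Dc(u)$ to this sum.

(2) If $g$ maps $\{x,y\}$ to $\{x',y\}$, then either $gx=x'$ and $g$ fixes $y$, or $g^2x=x'$ and $y=gx$. Exactly $|G_x|$ elements map $x$ to $x'$, and none is the identity.
\end{proof}

Random points will always be independent and uniform. Let $\C$ be a set of $n$ colours with $nD\geq(1-\gamma)v$, and let $F\subseteq\C$. Since $D/v\leq1/n$, conditioning on all points but one gives the following estimates.
\begin{itemize}
\item[(R1)] A pair with a random point fails to have a colour in $\C\setminus F$ with probability at most $\gamma+|F|/n$.
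\item[(R2)] If a pair $e$ has a random point that is not a point of the pair $e'$, then $e$ and $e'$ have the same colour with probability at most $1/n$.
\end{itemize}

A graph is {\em divisible} if $m$ divides its number of edges and $k-1$ divides all its degrees. A {\em fractional $K_k$-decomposition} gives nonnegative weights to the copies of $K_k$ so that each edge has total weight $1$. We quote three results.

\begin{Lemma}\label{lem:dec}{\rm\cite{BKLO,Kee,Yus}}
There is $\delta\in(0,1)$, depending only on $k$, such that every graph with a sufficiently large number $N$ of vertices and minimum degree at least $(1-\delta)N$ has a fractional $K_k$-decomposition. If the graph is also divisible, then it has a $K_k$-decomposition.
\end{Lemma}

\begin{Lemma}\label{lem:Kahn}{\rm\cite{Kahn}}
For every $\theta>0$ there is $\alpha=\alpha(m,\theta)>0$ such that the following holds. Give nonnegative weights to the edges of an $m$-uniform hypergraph, with total $w$. Suppose that the edges through any vertex have weight at most $1$, and the edges through any two vertices have weight at most $\alpha$. Then there are at least $(1-\theta)w$ disjoint edges.
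\end{Lemma}

\begin{Lemma}\label{lem:Mon}{\rm\cite{Mon}}
For every sufficiently large $\ell$ there is a bipartite graph of maximum degree at most $40$, with classes $I$ and $V_1\cup V_2$, where $|I|=3\ell$ and $|V_1|=|V_2|=2\ell$, such that for every $\ell$-subset $V'$ of $V_2$ there is a perfect matching between $I$ and $V_1\cup V'$.
\end{Lemma}

\section{Constructions for transitive groups}

We show that a large set of nonsingular colours covering almost all pairs is tileable when its size is divisible by $m$. The only further condition is that $k$ is even or $v$ is odd.

\subsection{Absorbers}

\begin{Lemma}\label{lem:gadget}
Let $L_1,\ldots,L_r$ be graphs on a vertex set $V$ with equally many edges, such that the degrees $d_{L_i}(x)$ agree modulo $k-1$ for each $x\in V$. Put $L=\bigcup_iL_i$. Then there is a graph $\Gamma$ on $V\cup W$, where $W$ is a set of new vertices, such that
\begin{itemize}
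\item[$(1)$] $\Gamma$ has no edge inside $V$;
\item[$(2)$] any two vertices of $V$ with a common neighbour in $\Gamma$ are adjacent in $L$;
\item[$(3)$] $\Gamma\cup L_i$ has a $K_k$-decomposition for every $i$.
\end{itemize}
\end{Lemma}

\begin{proof}
For each edge $e$ of $L$, join a set $W_e$ of $k-2$ new vertices to both ends of $e$. For each $x\in V$, join a set $W_x$ of new vertices to $x$, where
$$|W_x|\geq(k-2)^2d_L(x),\qquad |W_x|\equiv d_L(x)-d_{L_i}(x)\pmod{k-1}.$$
The last residue does not depend on $i$. Let $W_0$ be the set of all these new vertices.

Fix $i$ and take the cliques $e\cup W_e$ for $e\in L_i$. The number of edges from $x$ to $W_0$ that they miss is $(k-2)(d_L(x)-d_{L_i}(x))+|W_x|$, a multiple of $k-1$. Split the other ends of these edges into $(k-1)$-sets, each having at most one vertex outside $W_x$, and add $x$ to each set. Altogether we get edge-disjoint copies of $K_k$ covering $L_i$, all edges between $V$ and $W_0$, and a set $M_i$ of pairs of $W_0$.

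By Lemma \ref{lem:dec} there are arbitrarily large designs with block size $k$. Take one, on a set $W$, and place $W_0$ inside $W$ greedily so that no block contains three points of $W_0$. From the complete graph on $W$, delete the edges of every block that contains a pair of $M_1$, but keep $M_1$ itself. The resulting graph $\Gamma'$ contains all pairs of $W_0$. Let $\Gamma$ consist of $\Gamma'$ and the edges between $V$ and $W_0$. Then (1) and (2) hold.

The cliques for $i=1$ and the untouched blocks decompose $\Gamma\cup L_1$. Hence every $\Gamma\cup L_i$ is divisible. Removing the cliques for $i$ leaves the divisible graph $\Gamma'-M_i$. The number of pairs of $W$ missing from this graph is bounded independently of $|W|$, so Lemma \ref{lem:dec} gives (3).
\end{proof}

\begin{Lemma}\label{lem:abs}
There are constants $C$ and $\gamma\in(0,\delta/4]$, depending only on $k$, with the following property. Suppose that $k$ is even or $v$ is odd, and that $\C$ is a set of $n$ colours with
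\begin{equation}\label{eq:H}
n\geq1/\gamma,\qquad nD\geq(1-\gamma)v,\qquad c(u)\leq\gamma\ \text{ for all }u\in\C.
\end{equation}
Let $U,F\subseteq\C$ with $1\leq|U|\leq40$ and $|F|\leq\gamma n$. Then there is $T\subseteq\C\setminus(U\cup F)$ with $|T|\leq C$ such that $T\cup\{u\}$ is tileable for every $u\in U$.
\end{Lemma}

\begin{proof}
Write the degree vector $d(J)$ of a graph $J$ on $X$ as a formal sum of points. Given $h\in G$ and points $y,z$, choose random points $p,p'$. The {\em switch} of type $(h,y,z)$ is the pair of graphs
$$J^+=\{\{y,p\},\{p',z\},\{hp,hp'\}\},\qquad J^-=\{\{hy,hp\},\{hp',hz\},\{p,p'\}\}.$$
They use the same three orbits, and $d(J^+)-d(J^-)=y+z-hy-hz$.

For any points $x,y$, there is a list of at most $k$ types whose degree differences add up to $x-y$ modulo $k-1$. To see this, choose $g\in G$ with $gx=y$.
\begin{itemize}
\item If $k$ is even, take $(g,x,x)$ exactly $k/2$ times. The sum is $k(x-y)$.
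\item If $v$ is odd, write $g=fh^2$, where $f$ and $h$ are powers of $g$ and the order of $f$ is a power of $2$. Then $f$ fixes a point $z$. The types $(h,x,hx)$ and $(f,h^2x,z)$ give $x-h^2x$ and $h^2x-y$.
\end{itemize}

Fix $x$. For each $u\in U$ choose $y_u$ so that $\{x,y_u\}$ has colour $u$, and take switches whose unions $J_u^+,J_u^-$ satisfy $d(J_u^+)-d(J_u^-)\equiv x-y_u\pmod{k-1}$. Use new random points in every switch. At most $120k$ orbits occur in the switches. By (R1) and (R2), if $\gamma$ is small we can fix the random points so that these orbits are distinct colours in $\C\setminus(U\cup F)$. Let $K$ be the set of these colours, and put
$$L_u=\{\{x,y_u\}\}\cup J_u^+\cup\bigcup_{u'\neq u}J_{u'}^-.$$
The graph $L_u$ has exactly one edge of each colour in $K\cup\{u\}$. Modulo $k-1$ its degree vector is $2x+\sum_{u'\in U}d(J_{u'}^-)$, which does not depend on $u$.

Apply Lemma \ref{lem:gadget} to the graphs $L_u$, with $V$ the set of points that they meet. Up to isomorphism there are only finitely many such systems of graphs. So the resulting $\Gamma$ satisfies $e(\Gamma)+|K|\leq C$, where $C$ depends only on $k$ and not on $\gamma$.

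Map the vertices of $W$ to random points. By (R1), a given edge of $\Gamma$ fails to get a colour in $\C\setminus(U\cup F\cup K)$ with probability $O(\gamma)$. For two edges of $\Gamma$, either (R2) applies, or they join one vertex of $W$ to the two ends of an edge of some $L_u$. In both cases they get the same colour with probability at most $\gamma$, by \eqref{eq:H}. So if $\gamma$ is small enough in terms of $C$, some map gives the edges of $\Gamma$ distinct colours in $\C\setminus(U\cup F\cup K)$. Let $T$ consist of these colours and $K$. The cliques that decompose $\Gamma\cup L_u$ map to rainbow $k$-sets, and their colours partition $T\cup\{u\}$.
\end{proof}

\subsection{Almost complete tilings}

\begin{Lemma}\label{lem:almost}
Let $\xi>0$, and let $n$ be sufficiently large in terms of $k$ and $\xi$. Every set $\C$ of $n$ colours with $nD\geq(1-\delta/2)v$ has a tileable subset of size at least $(1-\xi)n$.
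\end{Lemma}

\begin{proof}
Put $\theta=\xi/3$. Choose random points $x_1,\ldots,x_N$, and let $\Lambda$ be the graph on $\{1,\ldots,N\}$ in which $ij$ is an edge when $\{x_i,x_j\}$ has a colour in $\C$. Let $E$ be the event that $\Lambda$ has minimum degree at least $(1-\delta)N$ and that its edges have distinct colours. Take $N$ large in terms of $k$ and $\theta$, and $n$ large in terms of $N$. By Chernoff's bound and (R2), $E$ has probability at least $1-\theta$. When $E$ holds, choose a fractional $K_k$-decomposition of $\Lambda$ by Lemma \ref{lem:dec}.

The expected number of edges of $\Lambda$ of a given colour is $\mu=\binom N2D/v\leq N^2/n$. For the colour set $B$ of a rainbow $k$-set, let $\mu\,\omega(B)$ be the expected total weight of the cliques with colour set $B$, counting zero when $E$ fails. The sets through one colour have $\omega$-weight at most $1$. Since all colours are regular graphs, the colours of two different pairs of indices are independent. So two given colours both occur with probability at most $\mu^2$, and the sets through both have $\omega$-weight at most $\mu$. Finally,
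$$m\sum_B\omega(B)\geq\frac{n\mu-\theta\binom N2}{\mu}=n-\frac{\theta v}{D}\geq(1-2\theta)n.$$
For large $n$, Lemma \ref{lem:Kahn} gives disjoint sets $B$ covering at least $(1-3\theta)n$ colours.
\end{proof}

\subsection{Complete tilings}

\begin{Theorem}\label{thm:tile}
There are $\eps_0>0$ and $n_0$, depending only on $k$, with the following property. Suppose that $k$ is even or $v$ is odd. Let $\C$ be a set of $n\geq n_0$ colours with $m\mid n$, $nD\geq(1-\eps_0)v$, and $c(u)\leq1/2$ for all $u\in\C$. Then $\C$ is tileable.
\end{Theorem}

\begin{proof}
Take $C$ and $\gamma$ from Lemma \ref{lem:abs}, and put $\eps_0=\min\{\gamma/2,\,2^{-k}/m\}$.

By Lemma \ref{lem:c}(1), fewer than $1/\gamma$ colours have $c(u)>\gamma$. We cover those in $\C$ one at a time. Take a pair $\{x,x'\}$ of such a colour and add $k-2$ random points. With probability at least $2^{2-k}$, no added point is joined to $x$ and $x'$ in the same colour. By (R1) and (R2), the probability of any other repeated colour, or of a new pair that has no unused colour $u'\in\C$ with $c(u')\leq\gamma$, is at most $m\eps_0+O(1/n)<2^{2-k}$. So a suitable rainbow $k$-set exists. After removing the boundedly many colours used in this way, we may assume \eqref{eq:H}. We still have $m\mid n$.

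Put $\beta=\gamma/(21C)$ and $\xi=\beta^C\gamma/(4C^2)$. For each $u\in\C$, repeated use of Lemma \ref{lem:abs} gives at least $\gamma n/C$ disjoint sets $T$ of size at most $C$ such that $T\cup\{u\}$ is tileable. Put each colour into a set $R$ independently with probability $\beta$. By Chernoff's bound we can arrange that $|R|\leq2\beta n$ and that, for every $u$, at least $2C\xi n$ of its sets $T$ lie in $R$. Enlarge $R$ so that its size $\ell$ is a multiple of $m$ between $2\beta n$ and $3\beta n$.

Choose a tileable set $R^*$ of $\ell$ colours disjoint from $R$, one rainbow $k$-set at a time, using Lemma \ref{lem:abs}. Put $V_2=R\cup R^*$, and let $V_1$ be a set of $2\ell$ further colours. Place the graph of Lemma \ref{lem:Mon} on $I\cup V_1\cup V_2$. For each $i\in I$, Lemma \ref{lem:abs} gives a set $T_i$ such that $T_i\cup\{u\}$ is tileable for every neighbour $u$ of $i$. We can choose these sets disjoint from each other and from $V_1\cup V_2$, because $4\ell+3C\ell\leq\gamma n$. Let $S=V_1\cup V_2\cup\bigcup_iT_i$.

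We claim that $S\setminus R_0$ is tileable whenever $R_0\subseteq R$ and $m\mid|R_0|$. Let $R_1$ be the union of $|R_0|/m$ of the colour sets that partition $R^*$, and put $V'=(R\setminus R_0)\cup R_1$. The matching between $I$ and $V_1\cup V'$ shows that $V_1\cup V'\cup\bigcup_iT_i$ is tileable. So is $R^*\setminus R_1$, and the claim follows. In particular $m\mid|S|$.

Since $|S|\leq\gamma n$ and $2\gamma\leq\delta/2$, Lemma \ref{lem:almost} tiles all but at most $\xi n$ colours of $\C\setminus S$. Cover each remaining colour $u$ by one of its tileable sets $T\cup\{u\}$ with $T\subseteq R$. These can be chosen disjoint, since they use at most $C\xi n$ colours of $R$ in all. Let $R_0$ be the set of colours of $R$ so used. Only $S\setminus R_0$ is left. Its size is a multiple of $m$, so $m\mid|R_0|$, and the claim completes the proof.
\end{proof}

\begin{Lemma}\label{lem:extend}
There is $\eps\in(0,1/4]$, depending only on $k$, such that if $|G|\leq\eps v^2$ and there are at most $\eps v^2$ singular pairs, then every core can be completed to a design by adding full block orbits.
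\end{Lemma}

\begin{proof}
A core covers at most $m\eps v^2+m^2|G|\leq2m^2\eps v^2$ pairs. Its uncovered orbits form a set $\C$ of $n$ colours with $m\mid n$ and $c(u)\leq1/2$ for all $u\in\C$. Since $v\leq|G|$, we have $v\geq1/\eps$. So for small $\eps$,
$$nD\geq v-1-4m^2\eps v\geq(1-\eps_0)v.$$
As $D\leq2\eps v$, this also gives $n\geq n_0$. Next, $k-1$ divides $2n$, and so it divides $nD$. It also divides the number of covered pairs through a point. Hence $k-1$ divides $v-1$, and $v$ is odd if $k$ is odd. Now apply Theorem \ref{thm:tile}.
\end{proof}

\section{Constructions for Suzuki groups}

In this section $k=2^j\geq4$, $\sigma=\pm2^a\equiv1\pmod{k-1}$, $q=2\sigma^2$ and $G=\Sz(q)$, with $a$ large. Implied constants depend only on $k$. The group $G$ has order $q^2(q-1)(q^2+1)$. We use the following facts (see \cite{Suz} and \cite[Section XI.3]{HB}).
\begin{itemize}
\item[(S1)] A Sylow $2$-subgroup $P$ has order $q^2$. Its centre $Z$ is elementary abelian of order $q$, and contains all involutions and all squares of $P$. Two elements of $P$ have the same square if and only if they lie in the same coset of $Z$. If $g\in P\setminus Z$, then $C_P(g)=\langle g\rangle Z$ and $g$ is not conjugate to $g^{-1}$.
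\item[(S2)] All involutions of $G$ are conjugate, and each involution of $Z$ has centralizer $P$. Every nonidentity element has a centralizer of order at most $q^2$.
\item[(S3)] There is a cyclic subgroup $A$ of order $2\sigma^2+2\sigma+1$ whose normalizer $H$ is maximal in $G$ and is a Frobenius group with kernel $A$ and cyclic complement of order $4$.
\end{itemize}

Let $X=G/H$. The action is primitive, of the degree $v$ stated in Theorem \ref{thm:Sz}. Every nontrivial subgroup of $A$ has normalizer $H$, so it fixes only one point. Hence the pointwise stabilizer of two points is cyclic of order $1$, $2$ or $4$.

Fix an involution $t\in Z$. The $|A|$ involutions of $H$ are conjugate in $H$. So $P$ is transitive on the set $\Phi=\Fix(t)$ of fixed points of $t$, with cyclic stabilizers of order $4$, and $|\Phi|=q^2/4=\sigma^4$. No nonidentity element fixes more points than $t$. A square root of an element centralizes it, so Lemma \ref{lem:c}(2) gives:
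\begin{equation}\label{eq:twin}
\text{if $x\neq x'$, then $\{x,y\}$ and $\{x',y\}$ lie in the same orbit for only $O(q^3)$ points $y$.}
\end{equation}
Since $v\sim q^4/4$, the singular pairs are exactly the pairs in short orbits. Such a pair is either fixed pointwise by an involution, or has a stabilizer of order $2$ that swaps its points. We cover the two kinds in turn.

\subsection{Pairs fixed by an involution}

\begin{Lemma}\label{lem:fixed}
There is a $G$-invariant packing $\Pk_1$ that covers exactly the pairs fixed pointwise by an involution.
\end{Lemma}

\begin{proof}
Call the orbits of $Z$ on $\Phi$ {\em classes}. The group $Z/\langle t\rangle$, of order $\sigma^2$, acts regularly on each class. By (S1), the set $Q=\{p\in P:p^2\in\langle t\rangle\}$ equals $P_xZ$ for every $x\in\Phi$. So $Q$ preserves every class. Also $Q$ is the normalizer of $P_x$ in $P$, so the fixed points of $P_x$ in $\Phi$ form the class of $x$. In particular $\bar P=P/\langle t\rangle$ acts faithfully on $\Phi$, and $|\bar P|=2|\Phi|$.

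Suppose that $p\in P\setminus\langle t\rangle$ stabilizes a pair $\{x,y\}$ in $\Phi$. Then $p^2\in P_x\cap Z=\langle t\rangle$, so $p\in Q$. If $p$ swaps the two points, they lie in one class. If it fixes them, then it generates $P_x$, and again they lie in one class. Conversely, two points of a class are swapped by an element of $Z$. Lemma \ref{lem:c}(2) applies to $\bar P$ with $\varphi=q/2$ and $\psi=q$, and shows that its function $c$ is at most $12/q$. So the singular pairs for $\bar P$ are exactly the pairs inside classes. There are $o(|\Phi|^2)$ of them.

Since $2^j-1$ divides $\sigma^2-1=2^{2a}-1$, we have $j\mid2a$. Regard $Z/\langle t\rangle$ as a vector space over the field of order $k$, and take as blocks the orbits on $\Phi$ of its one-dimensional subspaces. They cover exactly the pairs inside classes, and they are permuted by $P$ because $Z$ is central. The number of uncovered $\bar P$-orbits is
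$$\frac{|\Phi|(|\Phi|-\sigma^2)}{2|\bar P|}=\frac{\sigma^2(\sigma^2-1)}4.$$
This is divisible by the coprime numbers $k/2$ and $k-1$, and hence by $m$. So we have a core for $\bar P$, and Lemma \ref{lem:extend} gives a $P$-invariant design on $\Phi$.

Let $\Pk_1$ be the union of the images of this design under $G$. Since $C_G(t)=P$, the fixed set of each involution receives exactly one image. Two such sets share at most one point, because a cyclic group has at most one involution.
\end{proof}

\subsection{Pairs swapped by an involution}

Every remaining short orbit contains a pair $\{x,tx\}$ with trivial pointwise stabilizer. This condition holds exactly when $x$ lies in $\Omega=\{x\in X:P_x=1\}$. Indeed, if $P_x\neq1$, then an involution of $Z$ fixes $x$ and $tx$. Conversely, an involution that fixes $x$ and $tx$ is the only one to do so, so it commutes with $t$ and lies in $P_x$.

Two such pairs have the same stabilizer $\langle t\rangle$, so an element mapping one to the other lies in $P$. The remaining short orbits therefore correspond to the orbits of $P$ on $\Omega$. We call these {\em cells}; each has $q^2$ points. The sets $\Fix(z)$ with $z\in Z\setminus\{1\}$ are disjoint, since $H$ has cyclic Sylow $2$-subgroups. So the number of cells is
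$$s=\frac{v-(q-1)\sigma^4}{q^2}=\frac{\sigma(\sigma-1)(2\sigma^2-1)}2.$$
A point lies in $|A|(\sigma^4-1)$ pairs covered by $\Pk_1$ and in $4|A|s$ other singular pairs. Thus it lies in $O(q^3)$ singular pairs. Colours have degree $8|A|$, and
$$v-1=|A|\,(2\sigma^6-4\sigma^5+3\sigma^4-2\sigma^2+2\sigma-1).$$
Hence the total number of colours is
$$n^*=\frac{v-1-|A|(\sigma^4-1)-4|A|s}{8|A|}=\frac{\sigma^3(\sigma-2)(\sigma^2-1)}4.$$
Both $s$ and $n^*$ are divisible by $k/2$ and by $k-1$, and so by $m$. Put $h=k/2$.

\begin{Lemma}\label{lem:swapped}
There is a $G$-invariant packing $\Pk_2$ that covers exactly the $s$ remaining short orbits and $s(h-1)$ colours, and each of whose blocks contains a singular pair.
\end{Lemma}

\begin{proof}
A {\em cluster of rank $l$} is a set $B=\{x_1,tx_1,\ldots,x_l,tx_l\}$ such that the $x_i$ lie in distinct cells, and the $l(l-1)$ pairs $\{x_i,x_{i'}\}$, $\{x_i,tx_{i'}\}$ with $i<i'$ have distinct colours. It {\em uses} these cells and colours. A {\em system} is a family of clusters of rank at most $h$ in which no cell or colour is used twice.

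An orbit of pairs that meets a cluster $B$ meets it in a single $\langle t\rangle$-orbit of pairs, and the stabilizers of those pairs lie in $\langle t\rangle$. So the images of $B$ under $G$ cover that orbit exactly once. It therefore suffices to find a system of $s/h$ clusters of rank $h$.

Given a system, say that two points {\em clash} if they do not form a pair of an unused colour. This relation is symmetric and $G$-invariant. A system uses $O(q^2)$ colours, each of degree $O(q)$, so every point clashes with $O(q^3)$ points. A point $y$ {\em extends} a cluster $B$ of rank less than $h$ unless
\begin{itemize}
\item[(a)] $y$ clashes with a point of $B$, or
\item[(b)] two points of $B$ are joined to $y$ in the same colour.
\end{itemize}
If $y$ extends a member $B$ of the system and lies in an unused cell, we may replace $B$ by $B\cup\{y,ty\}$. By \eqref{eq:twin}, only $O(q^3)$ points fail to extend $B$. Hence
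\begin{equation}\label{eq:cells}
\text{in all but $O(q)$ cells, at least half of the points extend $B$.}
\end{equation}

Put $b=\lfloor s/(2h)\rfloor$, which has order $q^2$. By \eqref{eq:cells}, we can greedily choose a system of clusters $B_1,\ldots,B_b$ of rank $h-1$. Say that a cell {\em suits} $B_i$ if (b) holds for at most a quarter of its points. All but $O(q)$ cells suit any given $B_i$. So all but $O(q)$ cells suit at least $3b/4$ of the $B_i$. Call the other cells {\em exceptional}.

Now add $s/h-b$ clusters of rank $h$ greedily, starting each in an unused exceptional cell as long as there is one. This is possible by \eqref{eq:cells}, since at least $b$ cells are unused throughout. Exactly $b$ cells remain, and none is exceptional.

Extend as many of the $B_i$ as possible by points of these $b$ cells. Suppose that $B_1$, say, is not extended. Then some cell $O$ is unused. A fixed point of $O$ clashes with $O(q^3)$ points. So in all but $O(q)$ cells $O'$, it clashes with at most a proportion $1/(4k)$ of the points. By $P$-invariance, each point of such a cell $O'$ clashes with at most a proportion $1/(4k)$ of $O$. Consequently, for at least $3b/4-O(q)$ indices $i$, each of (a) and (b) excludes at most a quarter of $O$, and some point of $O$ extends $B_i$.

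By maximality, each of these $B_i$ has already been extended, from a cell $O_i$ say. The cells $O_i$ are distinct, so by \eqref{eq:cells} we can choose $i$ such that at least half of the points of $O_i$ extend $B_1$. Extend $B_i$ from $O$ instead of $O_i$. This uses fewer than $k$ new colours, and so creates only $O(q)$ new clashes with $B_1$. As $|O_i|=q^2$, some point of $O_i$ still extends $B_1$. This contradicts maximality.
\end{proof}

\section{Summary and proofs of the main theorems}

\noindent{\bf Proof of Theorem \ref{thm:main}:} Lemma \ref{lem:extend} completes every core. Conversely, suppose that $G$ acts on a design. To each block orbit without singular pairs, attach the number of orbits of pairs that it covers. Among any $m$ integers, some nonempty subfamily has sum divisible by $m$. Delete such subfamilies of block orbits until fewer than $m$ orbits without singular pairs remain. What is left is a core. \qed

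\medskip
\noindent{\bf Proof of Theorem \ref{thm:Sz}:} By Lemmas \ref{lem:fixed} and \ref{lem:swapped}, $\Pk_1\cup\Pk_2$ is a $G$-invariant packing that covers all singular pairs, and each of its blocks contains one. It leaves $n^*-s(h-1)$ orbits uncovered, a multiple of $m$. So it is a core. We have $|G|=O(q^5)$ and there are $O(q^7)$ singular pairs, whereas $v^2\sim q^8/16$. Theorem \ref{thm:main} gives the design. \qed

\medskip
These designs are not affine spaces, since $v$ is not a prime power. A projective space with $k$ points on a line has odd characteristic here, and its dimension would be $O(\log q)$. This is impossible for large $q$, because a nontrivial projective representation of $\Sz(q)$ in odd characteristic has degree at least $(q-1)\sqrt{q/2}$ when $q>8$ \cite{LS}.

\medskip
\noindent{\bf Proof of Theorem \ref{thm:Frob}:} (1) All orbits of pairs are full, and there are $n=(v-1)/(2d)$ of them. A full block orbit covers $m$ of them, and $m\mid n$ is the stated condition. So the condition is necessary. Assume that it holds.

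If $d\leq\eps v$, then Lemma \ref{lem:c}(2) with $\varphi=\psi=1$ gives $c\leq2\eps\leq1/2$. There are no singular pairs, the empty packing is a core, and Theorem \ref{thm:main} applies.

If $d>\eps v$, then $G$ is a Frobenius group. Its kernel is transitive, so it acts nontrivially on every irreducible constituent of the space of functions on $X$ with sum zero. Each such constituent is induced from the kernel \cite[Theorem 6.34]{Isa}, so it has dimension at least $d$. Let $M$ be the adjacency matrix of a colour. Its eigenvalues on this space have multiplicity at least $d$, and $\mathrm{tr}\,M^2=2dv$. So $M$ differs from the constant matrix with entries $2d/v$ by at most $\sqrt{2v}$ in operator norm. Assign any $m$ distinct colours to the edges of $K_k$. Replacing their matrices by the constant matrix one at a time shows that the number of $k$-tuples of points with these colours is at least
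$$(2\eps)^mv^k-m\sqrt{2v}\,v^{k-1}>0.$$
So any $m$ colours form a tileable set, and hence so do all $n$.

(2) In a cyclic design, a block with nontrivial stabilizer is a coset of the subgroup of order $k$. Counting differences then gives the necessity (see \cite{CM}). For $G=\Z_v$, Lemma \ref{lem:c}(2) gives $c\leq2/v$, so the only singular pairs are the pairs $\{x,x+v/2\}$ when $v$ is even. If $v\equiv1\pmod{k(k-1)}$, the empty packing is a core. If $v\equiv k\pmod{k(k-1)}$, take the cosets of the subgroup of order $k$. They cover the singular pairs, because $k$ is even when $v$ is, and they leave $(v-k)/2$ orbits. So they form a core, and Theorem \ref{thm:main} applies. \qed

\medskip
The thresholds in these theorems have not been made explicit. In particular, the paper does not determine the complete spectrum of cyclic $(v,5,1)$-designs.

It remains to decide for which $k$ infinitely many simple groups act primitively on $(v,k,1)$-designs other than projective spaces. Theorem \ref{thm:Sz} settles this for powers of $2$. The first open case is that of Steiner triple systems. There the point stabilizer must contain a Sylow $2$-subgroup, and a version of Theorem \ref{thm:main} for groups with several orbits would help in constructing the designs on the fixed sets.

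\end{document}
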